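\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\vr}{\varrho}
\newcommand{\ep}{\varepsilon}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\vm}{\mathbf{m}}
\newcommand{\tr}{\tilde\varrho}
\newcommand{\tu}{\tilde{\mathbf{u}}}
\newcommand{\bfphi}{\boldsymbol{\varphi}}
\newcommand{\Ov}[1]{\overline{#1}}
\newcommand{\Div}{{\rm div}_x}
\newcommand{\Grad}{\nabla_x}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\intO}[1]{\int_\Omega #1\dd x}

\begin{document}

\title{On the non-existence of bounded admissible solutions\\ to the compressible Euler system}
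\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the initial data for which the isentropic Euler system in two or more space dimensions has a bounded admissible weak solution on some time interval. We show that they form a meagre set in the little H\"older space of any exponent $\alpha<1$, and that in dimension three or higher this set misses Lipschitz data arbitrarily close to any constant state. The proof combines weak--strong uniqueness with a construction of shock-free implosions from arbitrarily small data. Related results are obtained for $L^\infty$ data and for the complete Euler system.
\end{abstract}

\section{Introduction}

An isentropic flow of an inviscid gas is determined by its density $\vr=\vr(t,x)$ and velocity $\vu=\vu(t,x)$, which obey the \emph{Euler system}
\begin{equation}\label{E1}
\begin{split}
\partial_t\vr+\Div(\vr\vu)&=0,\\
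\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\Grad p(\vr)&=0.
\end{split}
\end{equation}
We work on the flat torus $\Omega=\mathbb T^N$, $N\ge2$, and prescribe
\begin{equation}\label{E2}
\vr(0,\cdot)=\vr_0>0,\qquad \vu(0,\cdot)=\vu_0 .
\end{equation}

\subsection{Pressure and energy}

The pressure is $p(\vr)=a\vr^\gamma$, with $a>0$ and $\gamma>1$. In terms of the momentum $\vm=\vr\vu$, the energy reads
\[
E(\vr,\vm)=\frac{|\vm|^2}{2\vr}+H(\vr),\qquad H(\vr)=\frac{p(\vr)}{\gamma-1},
\]
with $E(0,0)=0$ and $E(0,\vm)=\infty$ for $\vm\neq0$. Smooth flows conserve energy. Weak solutions are required to satisfy
\begin{equation}\label{E3}
\partial_tE+\Div\big[(E+p)\vu\big]\le0,
\end{equation}
or at least the integrated inequality
\begin{equation}\label{E4}
\intO{E(\vr,\vm)(\tau,\cdot)}\le\intO{E(\vr_0,\vr_0\vu_0)}\quad\mbox{for a.a. }\tau>0 .
\end{equation}

\subsection{Classical and weak solutions}

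A solution on $[0,T_*)$ is called \emph{classical} if, on each interval $[0,T]$ with $T<T_*$, it is bounded and Lipschitz in $(t,x)$ and its density is bounded away from zero. Smooth data have a classical solution for a short time, see Majda \cite{Maj}. A weak solution is called \emph{admissible} if it satisfies \eqref{E4}. As we are after non-existence, we deliberately impose the weaker of the two energy conditions.

If $N=1$, all bounded data give rise to a global \emph{bounded} weak solution satisfying \eqref{E3}, see DiPerna \cite{DiP} and Lions, Perthame, Souganidis and Tadmor \cite{LPS,LPT}. Much of the theory for $N\ge2$ is set in the same class. This is true of the classical relative entropy method \cite{Daf}, and of the convex integration solutions of De Lellis and Sz\'ekelyhidi \cite{DS}. The latter exist for dense sets of data, as shown by Chiodaroli and Feireisl \cite{CF} locally in time and by Boutros and Markfelder \cite{BM} globally in time. Existence for arbitrary bounded data is the first open problem in the survey \cite{Fei}. We ask whether the one-dimensional theorem has a counterpart for $N\geq2$, even in the most modest form:
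\begin{quote}
Do continuous data that are uniformly close to a constant state admit a bounded admissible weak solution, at least for a short time?
\end{quote}

Two kinds of earlier results bear on this question. Brenner \cite{Bre} proved that linear symmetric hyperbolic systems with non-commuting coefficients are ill posed in $L^p$, $p\ne2$, and Rauch \cite{Rau} deduced that $BV$ estimates fail for quasilinear systems. These results exclude estimates proportional to the size of the data. They do not show that a small wave ever becomes large, since it may form a shock first. Flows with unbounded amplitude go back to Guderley \cite{Gud}. Shock-free examples are due to Jenssen and Tsikkou \cite{JT}, and smooth ones to Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} and to Buckmaster, Cao-Labora and G\'omez-Serrano \cite{BCG}. These implosions start from data of large oscillation. We know of no earlier example with data close to a constant state of positive density.

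\subsection{Main result}

The answer to the question is negative, and remains so for the larger class of \emph{dissipative solutions} recalled in Section \ref{D}, which exist for all data of finite energy.

For $0<\alpha<1$, let $h^\alpha$ be the closure of the smooth functions in $C^{0,\alpha}(\Omega)$, and let $h^0=C(\Omega)$. The phase space
\[
X^\alpha=\big\{[\vr_0,\vu_0]\in h^\alpha\ \big|\ \vr_0>0\big\}
\]
is an open subset of a Banach space, hence a Baire space.

\begin{definition}\label{tame}
The data $[\vr_0,\vu_0]$ are \emph{$q$-tame} if there are $T>0$, a non-empty open set $B\subset\Omega$, and a dissipative solution on $[0,T]$ with these data such that $\vr\in L^q((0,T)\times B)$.
\end{definition}

\begin{theorem}\label{T1}
Let $N\ge2$ and $\gamma>1$. There is a finite exponent $q=q(N,\gamma)$ for which the following holds.
\begin{itemize}
\item[(i)] For every $0\le\alpha<1$, the set of $q$-tame data is meagre in $X^\alpha$.
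\item[(ii)] If $N\ge3$, then any $W^{1,\infty}$-neighbourhood of a constant state $[\Ov\vr,\Ov\vu]$, $\Ov\vr>0$, contains data such that $\vr\notin L^q((0,T)\times\Omega)$ for every $T>0$ and every dissipative solution on $[0,T]$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{C1}
Let $N\ge2$, $\gamma>1$ and $\alpha<1$. Arbitrarily close in $C^{0,\alpha}$ to any constant state of positive density, there are data for which \eqref{E1}, \eqref{E2} has no bounded admissible weak solution on any time interval. If $N\ge3$, the same is true for $\alpha=1$.
\end{corollary}

\begin{proof}
Admissible weak solutions are dissipative solutions, and bounded densities belong to $L^q$. For $\alpha<1$ use part (i) and Baire's theorem; for $\alpha=1$ use part (ii).
\end{proof}

Theorem \ref{T1} does not exclude admissible weak solutions of low integrability. Its main ingredient is the existence of implosions with small data.

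\begin{theorem}\label{T2}
Let $N\ge2$ and $\gamma>1$. There is a finite exponent $q=q(N,\gamma)$ such that, for any $\Ov\vr>0$, there are $R>0$ and radially symmetric classical solutions $[\vr_j,\vu_j]$, $j=1,2,\dots$, of \eqref{E1} in $[0,1)\times\R^N$ with these properties:
\begin{itemize}
\item $[\vr_j,\vu_j]=[\Ov\vr,0]$ for $|x|\ge R$;
\item the initial data $[\vr_j,\vu_j](0,\cdot)$ are bounded in $W^{1,\infty}$ and tend to $[\Ov\vr,0]$ uniformly as $j\to\infty$; if $N\ge3$, they converge in $W^{1,\infty}$;
\item for each $j$, we have $\vr_j(t,0)\to\infty$ as $t\to1$, and $\int_0^1\int_{|x|<R}\vr_j^q\dd x\dd t=\infty$.
\end{itemize}
\end{theorem}

The scheme of the proof of Theorem \ref{T1} is due to Feireisl, Klingenberg and Markfelder \cite{FKM}. They observed that weak--strong uniqueness transfers a constraint satisfied by a family of weak solutions to the classical solution issued from the limit of their data. They concluded that the data reached by certain convex integration schemes are nowhere dense. Here the constraint is a bound on the density. Category arguments have also been used for the incompressible Euler system, by Galeati \cite{Gal} for generic well-posedness in the plane and by Guerra, Koch and Lindberg \cite{GKL} for generic non-existence in classes with the wrong scaling. Our argument has the following steps.
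\begin{itemize}
\item A bound on the density of dissipative solutions is inherited by the classical solution starting from a limit of their data, see Sections \ref{D} and \ref{WS}.
\item We prove Theorem \ref{T2} in Section \ref{I}. The time-reversed flow is built by prescribing the density at the centre and using the \emph{radius} as the evolution variable. In this direction the system has a maximum principle, and the outgoing waves can be kept rarefactive.
\item A rescaled implosion can be inserted wherever a solution is constant. Thus the inherited bound fails for a dense set of data, see Section \ref{F}.
\end{itemize}
Bounded measurable data and the complete Euler system are treated in Section \ref{C}.

\section{Dissipative solutions}\label{D}

\subsection{Definition}

\begin{definition}[dissipative solution]\label{DD}
Let $c_0=\min\{\frac12,\frac1{N(\gamma-1)}\}$. A pair
\[
\vr\in C_{\rm weak}([0,T];L^\gamma(\Omega)),\ \vr\ge0,\qquad \vm\in C_{\rm weak}([0,T];L^{\frac{2\gamma}{\gamma+1}}(\Omega;\R^N)),
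\]
with initial value $[\vr_0,\vr_0\vu_0]$, is a \emph{dissipative solution} if there is a family $\mathfrak R(t)$ of symmetric positive semi-definite matrix-valued measures on $\Omega$, weakly-$*$ measurable in $t$, such that:
\begin{itemize}
\item for all $\tau\in[0,T]$ and $\varphi\in C^1([0,T]\times\Omega)$,
\[
\Big[\intO{\vr\varphi}\Big]_{t=0}^{t=\tau}=\int_0^\tau\intO{\big[\vr\partial_t\varphi+\vm\cdot\Grad\varphi\big]}\dd t;
\]
\item for all $\tau\in[0,T]$ and $\bfphi\in C^1([0,T]\times\Omega;\R^N)$,
\[
\begin{split}
\Big[\intO{\vm\cdot\bfphi}\Big]_{t=0}^{t=\tau}&=\int_0^\tau\intO{\Big[\vm\cdot\partial_t\bfphi+\frac{\vm\otimes\vm}{\vr}:\Grad\bfphi+p(\vr)\Div\bfphi\Big]}\dd t\\
&\quad+\int_0^\tau\int_\Omega\Grad\bfphi:{\rm d}\mathfrak R(t)\dd t;
\end{split}
\]
\item for a.a.\ $\tau\in(0,T)$, with $\mathcal D(\tau)={\rm trace}\,\mathfrak R(\tau)(\Omega)$,
\[
\intO{E(\vr,\vm)(\tau,\cdot)}+c_0\mathcal D(\tau)\le\intO{E(\vr_0,\vr_0\vu_0)}.
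\]
\end{itemize}
\end{definition}

Admissible weak solutions correspond to $\mathfrak R=0$. In general, dissipative solutions represent the barycentres of dissipative measure-valued solutions; for their existence see Breit, Feireisl and Hofmanov\'a \cite{BFH}. Vacuum is allowed, and we set $\vu=0$ where $\vr=0$.

\subsection{Relative energy}

Given a classical solution $[\tr,\tu]$, put
\[
\mathcal E=\intO{\Big[\frac12\vr|\vu-\tu|^2+H(\vr)-H'(\tr)(\vr-\tr)-H(\tr)\Big]}.
\]
The following estimate is standard, cf.\ \cite{Daf,GSW}. We include the proof because our classical solutions are only Lipschitz.

\begin{lemma}\label{RE}
Let $[\vr,\vm]$ be a dissipative solution and $[\tr,\tu]$ a classical solution on $[0,T]$. Then $\mathcal E(\tau)\le\mathcal E(0)\exp(C\tau\|\Grad\tu\|_{L^\infty})$ for a.a.\ $\tau\in(0,T)$, where $C=C(N,\gamma)$.
\end{lemma}

\begin{proof}
We have
\[
\mathcal E=\intO{\Big[E(\vr,\vm)-\vm\cdot\tu+\vr\Big(\frac12|\tu|^2-H'(\tr)\Big)+p(\tr)\Big]}.
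\]
Use mollifications of $\frac12|\tu|^2-H'(\tr)$ and $\tu$ as test functions. The term containing $\mathfrak R$ is at most $C\|\Grad\tu\|_{L^\infty}\int_0^\tau\mathcal D\dd t$, and the other terms converge by dominated convergence. The energy inequality and the equations for $[\tr,\tu]$ then give
\[
\begin{split}
\mathcal E(\tau)+c_0\mathcal D(\tau)&\le\mathcal E(0)-\int_0^\tau\intO{\vr(\vu-\tu)\otimes(\vu-\tu):\Grad\tu}\dd t\\
&\quad-\int_0^\tau\intO{\big[p(\vr)-p'(\tr)(\vr-\tr)-p(\tr)\big]\Div\tu}\dd t+C\|\Grad\tu\|_{L^\infty}\int_0^\tau\mathcal D\dd t .
\end{split}
\]
Since $p=(\gamma-1)H$, Gronwall's lemma applies to $\mathcal E+c_0\mathcal D$.
\end{proof}

\section{A consequence of weak--strong uniqueness}\label{WS}

Fix $q<\infty$. For an open set $B\subset\Omega$ and an integer $k\geq1$, let $\mathcal F(B,k)$ consist of the data in $X^0$ that admit a dissipative solution on $[0,1/k]$ with
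\begin{equation}\label{W1}
\int_0^{1/k}\int_B\vr^q\dd x\dd t\le k .
\end{equation}
Any $q$-tame datum in $X^0$ belongs to one of the sets $\mathcal F(B,k)$, with $B$ taken from a fixed countable family of balls.

\begin{lemma}\label{LW}
Let $[\tr,\tu]$ be a classical solution on $[0,T_*)$, $T_*\le1/k$, whose data are a uniform limit of elements of $\mathcal F(B,k)$. Then $\int_0^{T_*}\int_B\tr^q\dd x\dd t\le k$.
\end{lemma}

\begin{proof}
Let $[\vr_i,\vm_i]$ be the corresponding dissipative solutions satisfying \eqref{W1}, and let $T<T_*$. Their relative energies with respect to $[\tr,\tu]$ tend to zero at $t=0$. By Lemma \ref{RE},
\[
H(\vr_i)-H'(\tr)(\vr_i-\tr)-H(\tr)\to0\quad\mbox{in }L^1((0,T)\times\Omega).
\]
As $H$ is strictly convex, a subsequence of $\vr_i$ converges to $\tr$ almost everywhere. Apply Fatou's lemma and let $T\to T_*$.
\end{proof}

\section{Implosion from small data}\label{I}

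This section contains the proof of Theorem \ref{T2}. We construct a flow that is singular at $t=0$, $x=0$ and relaxes to a constant state without forming a shock. At the end we reverse time.

\subsection{Radial flows}

Put
\[
n=N-1\ge1,\qquad\theta=\frac{\gamma-1}2,\qquad c=\sqrt{p'(\vr)},\qquad\sigma=\frac c\theta .
\]
For $\vr=\vr(t,r)$ and $\vu=u(t,r)x/r$, $r=|x|$, the Euler system is equivalent to the following equations for the Riemann invariants $w=\sigma+u$ and $z=\sigma-u$:
\begin{equation}\label{I1}
w_t+\lambda_+w_r=-\frac{ncu}r,\qquad z_t-\lambda_-z_r=-\frac{ncu}r,\qquad\lambda_\pm=c\pm u .
\end{equation}
If $[\sigma,u](t,r)$ is a solution and $h>0$, so are $[\sigma,-u](-t,r)$, $[\sigma,u](ht,hr)$ and $h[\sigma,u](t,r/h)$. The last symmetry allows us to assume that the sound speed at density $\Ov\vr$ equals $1$.

Fix $\mu=\mu(\gamma)\in(0,\frac14]$ so that the four quotients $(c^2\pm\theta u^2)/\lambda_+^2$ and $(c^2\pm\theta u^2)/\lambda_-^2$ lie in $[\frac12,2]$ on the set
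\[
\mathcal S=\{\sigma>0,\ |u|<\mu c\}.
\]
In $\mathcal S$ we may treat $r$ as the evolution variable, a device familiar from boundary control theory \cite{LR}. With $D_\pm=\partial_r\pm\lambda_\pm^{-1}\partial_t$, system \eqref{I1} reads
\begin{equation}\label{I2}
D_+w=\frac{nc}{2r\lambda_+}(z-w),\qquad D_-z=\frac{nc}{2r\lambda_-}(w-z).
\end{equation}
We call the integral curves of $D_+$ \emph{outgoing} and those of $D_-$ \emph{incoming}. Both are parametrized by $r$.

Set $P=-w_t$ and $Q=-z_t$. Up to factors, these are the rarefaction/compression characters of Cai, Chen and Wang \cite{CCW}. Differentiating \eqref{I2} in $t$, and using $c_t=-\frac\theta2(P+Q)$ and $u_t=\frac12(Q-P)$, we obtain for smooth solutions
\begin{align}
2\lambda_+^2D_+P&=-\big[(\theta+1)P+(\theta-1)Q\big]P+\frac nr\big[(c^2-\theta u^2)Q-(c^2+\theta u^2)P\big],\label{I3}\\
2\lambda_-^2D_-Q&=\big[(\theta+1)Q+(\theta-1)P\big]Q+\frac nr\big[(c^2-\theta u^2)P-(c^2+\theta u^2)Q\big].\label{I4}
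\end{align}
Moreover, $D_-w=D_+w+(\lambda_+^{-1}+\lambda_-^{-1})P$, whence
\begin{equation}\label{I5}
D_-u=\frac c{\lambda_+\lambda_-}\Big(P-\frac{ncu}r\Big).
\end{equation}

We shall use two elementary comparison principles.

\begin{lemma}\label{LC}
{\rm (a)} Consider a smooth solution of \eqref{I2} in $[0,\infty)\times[r_0,r_1]$ with values in a compact subset of $\mathcal S$. Let $Y_1,Y_2$ be bounded $C^1$ functions satisfying
\[
D_+Y_1=a_{11}Y_1+a_{12}Y_2,\qquad D_-Y_2=a_{21}Y_1+a_{22}Y_2,
\]
with bounded coefficients and $a_{12},a_{21}\ge0$. If $Y_1,Y_2\ge0$ for $r=r_0$ and $Y_1\ge0$ for $t=0$, then $Y_1,Y_2\ge0$.

{\rm (b)} Let $y'\le(M^2-y^2)/G$ on $[0,s]$, with constants $M\geq0$, $G>0$. Then $y(s)\le\max\{M,y(0)\}$ and $y(s)\le M+G/s$.
\end{lemma}

\begin{proof}
(a) As $r$ decreases, an incoming curve reaches $r=r_0$, and an outgoing curve reaches $r=r_0$ or $t=0$. Let $f(r)=\sup_t\max\{0,-Y_1,-Y_2\}$. Integration along these curves gives $f(r)\le C\int_{r_0}^rf$, so $f=0$.

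(b) Wherever $y>M$ we have $(y-M)'\le-(y-M)^2/G$.
\end{proof}

\subsection{The profile and the approximate problem}

Define $\kappa$ and $K$, which depend only on $N$, by
\begin{equation}\label{I6}
48^{-n}\log\frac1{12\kappa}=18,\qquad K=\log\frac{16}\kappa .
\end{equation}
Let $\beta>0$ satisfy $K\beta\le\frac14$. It will be decreased finitely many times, in terms of $N$ and $\gamma$ only. Until it is fixed, constants $C$ depend only on $N$ and $\gamma$. For $\ell>0$ put
\[
c_\ell=1+\ell^{-\beta},\qquad\Phi(\ell)=\frac{c_\ell}\theta,\qquad A(\ell)=-\ell\,\Phi'(\ell)=\frac\beta\theta\ell^{-\beta}\le\beta\,\Phi(\ell).
\]
We note that
\begin{equation}\label{I7}
\Phi(\ell_1)-\Phi(\ell_2)=\int_{\ell_1}^{\ell_2}A(s)\frac{{\rm d}s}s,\qquad A(\ell)\le A(s)\le2A(\ell)\quad\mbox{for }\frac{\kappa\ell}{16}\le s\le\ell .
\end{equation}
Let $L(t)$ be the inverse of the increasing function $\ell\mapsto\ell/c_\ell$, with $L(0)=0$. The quotient $L(t)/t=c_{L(t)}$ is decreasing. In particular, $L(t)\ge t$ and $0\leq L'(t)\le c_{L(t)}$.

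\begin{proposition}\label{PP}
There are $\beta,C>0$, depending only on $N$ and $\gamma$, and a locally Lipschitz solution of \eqref{I1} in $[0,\infty)^2\setminus\{(0,0)\}$ such that, with $\xi=L(t)+r$,
\begin{equation}\label{I8}
\tfrac12\xi^{-\beta}\le c-1\le2\xi^{-\beta},\qquad0\le u\le Cr\xi^{-1-\beta},
\end{equation}
and, for $\xi\ge2$,
\begin{equation}\label{I9}
|\nabla_{t,r}[\sigma,u]|\le\frac C\xi\quad\mbox{if }N=2,\qquad|\nabla_{t,r}[\sigma,u]|\le\frac C{\xi\log\xi}\quad\mbox{if }N\ge3 .
\end{equation}
\end{proposition}

To prove it, take $0<\ep<1$ and a smooth function $\phi$ that is constant on $[0,\ep]$, equals $\Phi$ on $[2\ep,\infty)$, and satisfies $\Phi'\le\phi'\le0$. Then
\begin{equation}\label{I10}
\phi\le\Phi,\qquad\phi(\ell)\ge\Phi(2\ell)\ge\Phi(\ell)-A(\ell)\quad\mbox{for }\ell\ge\ep .
\end{equation}
Let $r_0=\ep/32$. We solve \eqref{I2} for $t\ge0$, $r\ge r_0$ with
\begin{equation}\label{I11}
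w(t,r_0)=z(t,r_0)=\phi(L(t)),\qquad w(0,r)=b(r):=\phi(\kappa r).
\end{equation}
The data are smooth and constant near the corner. By Theorem \ref{TA}(b), there is a maximal interval $[r_0,r_*)$ of existence of a smooth solution. On each strip $r_0\le r\le r_1<r_*$, this solution has bounded first derivatives and takes values in a compact subset of $\mathcal S$. We shall prove that $r_*=\infty$, with estimates independent of $\ep$.

The incoming curve through $(t,r)$ meets the line $r=r_0$ at a time $v\ge t$. We call $\ell=L(v)$ the \emph{label} of the point; thus $v=\ell/c_\ell$. The label is constant along incoming curves and increases with $r$ along outgoing curves. We write $A$ for $A(\ell)$.

Points with label $\ell\le\ep$ need no estimates. Indeed, the incoming curve of the constant state $w=z=\phi(0)$ with label $\ep$ meets $t=0$ at the radius $r_0+\theta\phi(0)\ep/c_\ep\le2\ep<\ep/\kappa$. The data \eqref{I11} are constant below this curve, so uniqueness gives
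\begin{equation}\label{I12}
w=z=\phi(0),\quad P=Q=0,\quad r\le2\ep\qquad\mbox{whenever }\ell\le\ep .
\end{equation}

\subsection{Estimates of the amplitude}

\begin{lemma}\label{LA}
Let $r_1<r_*$, and assume $P(0,r)\ge0$ for $r_0\le r\le r_1$. Then $P,Q,u\ge0$ for $r\le r_1$. At any point with $r\le r_1$ and label $\ell\ge\ep$,
\begin{gather}
\Phi(\ell)-A\le z\le w\le\Phi(\ell)+2KA,\qquad u\le CA\min\{1,r/\ell\},\label{A1}\\
\tfrac12c_\ell\le\lambda_\pm\le2c_\ell,\qquad r\le3\ell,\qquad r\ge\ell/2\ \mbox{ if }t=0.\label{A2}
\end{gather}
If, in addition, $r\le\ell/16$, then $w\le\Phi(\ell/2)$, and the outgoing curve through the point meets $r=r_0$ at a point with label at least $3\ell/4$.
\end{lemma}

\begin{proof}
Regard \eqref{I3}, \eqref{I4} as a linear system for $P,Q$, with the quadratic terms included in the diagonal coefficients. For $r=r_0$ we have $P=Q=-\phi'L'\ge0$. Thus $P,Q\ge0$ by Lemma \ref{LC}(a). Next, $u\ge0$ by \eqref{I5}, since $u=0$ for $r=r_0$. Hence $z$ is non-decreasing along incoming curves and $w$ is non-increasing along outgoing curves. Together with $w_t\le0$, this yields
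\begin{equation}\label{A3}
\phi(\ell)\le z\le w\le b(r).
\end{equation}
The lower bound in \eqref{A1} now follows from \eqref{I10}. As $\phi$ is non-increasing, we also have
\[
\lambda_\pm\ge(1-\mu)\theta\phi(\ell)\ge\tfrac12c_\ell\quad\mbox{at all points with label at most }\ell .
\]

Suppose $r\le\ell/16$. Then $v-t\le2r/c_\ell$. Along the outgoing curve, traced towards smaller radii, time decreases by at most a further $2r/c_\ell$. This curve therefore reaches $r=r_0$ at a time
\[
v'\ge v-\frac{4r}{c_\ell}=v\Big(1-\frac{4r}\ell\Big)\geq\frac{3v}4 .
\]
Its label there is $L(v')\ge\ell v'/v\ge\ell-4r\geq3\ell/4$. Consequently,
\[
w\le\phi(\ell-4r)\le\Phi(\ell/2),\qquad2u\le\phi(\ell-4r)-\phi(\ell)\le CAr/\ell .
\]
If $r\ge\ell/16$, then $w\le\Phi(\kappa\ell/16)\le\Phi(\ell)+2KA$ by \eqref{A3} and \eqref{I7}. This proves \eqref{A1} in both cases.

It follows that $\lambda_\pm\le(1+\mu)(1+2K\beta)c_\ell\le2c_\ell$. Along the incoming curve we then have
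\begin{equation}\label{A4}
\tfrac12c_\ell(v-t)\le r-r_0\le2c_\ell(v-t),
\end{equation}
and the rest of \eqref{A2} follows from $c_\ell v=\ell$.
\end{proof}

The next lemma explains the choice of $b$. The boundary value of $w$ lags behind the values at the centre by a fixed factor in scale. This creates enough outflow to make the outgoing waves rarefactive.

\begin{lemma}\label{LS}
We have $P(0,r)\ge0$ for all $r\in[r_0,r_*)$.
\end{lemma}

\begin{proof}
By \eqref{I1} and \eqref{I11},
\begin{equation}\label{S1}
P(0,r)=\lambda_+b'(r)+\frac{ncu}r .
\end{equation}
For $r\le\ep/\kappa$ we have $b=\phi(0)$. Lemma \ref{LC}(a), applied to $\phi(0)-w$ and $\phi(0)-z$, gives $2u(0,r)=\phi(0)-z(0,r)\ge0$. So $P(0,r)\ge0$ in this range.

By continuity, it remains to show the following: if $\ep/\kappa\le r_1<r_*$ and $P(0,\cdot)\ge0$ on $[r_0,r_1]$, then $P(0,r_1)>0$. Let $\ell$ be the label of $(0,r_1)$. By \eqref{I12} and \eqref{A2}, we have $\ell>\ep$ and $\ell/2\le r_1\le3\ell$. Along the incoming curve with this label,
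\[
D_-z=g\,(w-z),\qquad0<g=\frac{nc}{2r\lambda_-}\le\frac nr,
\]
and $w=z$ at $r=r_0$. Therefore $z(0,r_1)=\int w\dd\pi$, where $w$ is evaluated along the curve and $\pi$ is the probability measure on $[r_0,r_1]$ with
\[
\pi([r_0,r])=\exp\Big(-\int_r^{r_1}g\Big)\ge\Big(\frac r{r_1}\Big)^n .
\]
In particular, $\pi([r_0,\ell/16])\ge48^{-n}$. For $r\le\ell/16$, Lemma \ref{LA} together with \eqref{I7} and \eqref{I10} gives
\[
b(r_1)-w\ge\Phi(6\kappa\ell)-\Phi(\ell/2)\ge A\log\frac1{12\kappa}.
\]
For $\ell/16\le r\le r_1$, we use \eqref{A3} and \eqref{I7} to obtain
\[
w-b(r_1)\le\phi(\kappa r)-\phi(\kappa r_1)\le\Phi(\kappa\ell/16)-\Phi(3\kappa\ell)\le2A\log48\le8A .
\]
In view of \eqref{I6},
\[
2u(0,r_1)=\int\big(b(r_1)-w\big)\dd\pi\ge18A-8A=10A .
\]
On the other hand, $-r_1b'(r_1)\le A(\kappa r_1)\le2A$ and $\lambda_+\le2c$. Thus \eqref{S1} yields
\[
P(0,r_1)\ge\frac c{r_1}(5A-4A)>0.\qedhere
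\]
\end{proof}

The conclusions of Lemma \ref{LA} therefore hold for all $r<r_*$.

\subsection{Estimates of the derivatives}

\begin{lemma}\label{LG}
Let $\beta$ be sufficiently small. At any point with $r<r_*$ and label $\ell\ge\ep$,
\begin{equation}\label{G1}
Q\le C\frac{Ac_\ell}\ell,\qquad P\le C\frac{c_\ell^2}\ell,\qquad\mbox{and}\qquad P\le C\frac{Ac_\ell}\ell\quad\mbox{if }r\le\frac\ell{16}.
\end{equation}
If $N\ge3$ and $r\ge9$, then $P\le C(\beta)/(r\log r)$.
\end{lemma}

\begin{proof}
\emph{Step 1: incoming waves.} Fix the incoming curve with label $\ell$, and set $\Lambda=Ac_\ell/\ell\le C\beta c_\ell^2/\ell$. Integrating \eqref{I5} along the curve, and using $P\ge0$, \eqref{A1} and \eqref{A2}, we get
\begin{equation}\label{G2}
\int_{r_0}^rP\dd s\le Cc_\ell\Big(u(r)+\int_{r_0}^r\frac us\dd s\Big)\le C\Lambda r .
\end{equation}
Integration by parts then gives $\int_{r_0}^rs^{-3/4}P\dd s\le C\Lambda r^{1/4}$. By \eqref{I4} and the choice of $\mu$,
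\[
D_-\big(r^{1/4}Q\big)\le C\,\frac{P+Q}{c_\ell^2}\,r^{1/4}Q+nr^{-3/4}P,
\]
while $Q=-\phi'(\ell)L'(v)\le\Lambda$ at $r=r_0$. As long as $Q\le c_\ell^2/\ell$, we have $\int_{r_0}^r(P+Q)c_\ell^{-2}\dd s\le C$, by \eqref{G2} and $r\le3\ell$. Gronwall's lemma yields $Q\le C\Lambda$. For small $\beta$ this is strictly less than $c_\ell^2/\ell$, so the bound holds along the whole curve.

\emph{Step 2: outgoing waves.} We have $c^2/\lambda_+^2\ge1-2u/c\ge1-CA/c_\ell$, and $rQ/c_\ell^2\le CA/c_\ell$ by Step 1. Hence \eqref{I3} implies
\begin{equation}\label{G3}
rD_+P\le-\frac{rP^2}{2\lambda_+^2}-\Big(\frac n2-C\frac A{c_\ell}\Big)P+nQ .
\end{equation}
As $A/c_\ell\le C\beta$, we may assume that the bracket is at least $\frac14$. We decrease $\beta$ so that also $u\le\frac12\mu c$, which is possible by \eqref{A1}.

Let $r\le\ell/16$. By Lemma \ref{LA}, the outgoing curve leading to our point starts on $r=r_0$, where $P=Q$, and its labels lie in $[3\ell/4,\ell]$. Thus $Q\le C\Lambda$ along it. By \eqref{G3} and \eqref{I12}, $rD_+P\le nQ-\frac14P$ along it, so $P\le C\Lambda$.

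Let $r\ge\ell/16$; then $r/2\ge r_0$. Trace the outgoing curve back until the radius equals $r/2$, or $t=0$, or the label equals $\ep$, whichever occurs first. By \eqref{A2}, the labels on this arc lie in $[\ell/96,\ell]$. Hence
\[
D_+P\le-\frac{P^2}{Cc_\ell^2}+C\frac{c_\ell^2}{\ell^2}
\]
on the arc. In the first case the radius varies by at least $\ell/32$. In the other two cases the starting value of $P$ is at most $Cc_\ell^2/\ell$, by \eqref{S1} and \eqref{A1}, or by \eqref{I12}. In each case Lemma \ref{LC}(b) gives $P\le Cc_\ell^2/\ell$.

\emph{Step 3: the case $N\ge3$.} Now $n\ge2$. Where $r\ge3$ we have $\ell\ge r/3\geq1$ and $c_\ell\le2$, and $Y=rP$ is bounded by Step 2. By \eqref{G3},
\[
rD_+Y\le-\frac{Y^2}{2\lambda_+^2}+\Big(1-\frac n2+C\frac A{c_\ell}\Big)Y+nrQ\le-\frac{Y^2}C+Cr^{-\beta}.
\]
Given a point with $r\ge9$, trace the outgoing curve back until the radius equals $\sqrt r$ or $t=0$. In the latter case the starting value satisfies $Y\le ncu\le Cr^{-\beta/2}$. Lemma \ref{LC}(b), in the variable $\log r$, gives $Y\le Cr^{-\beta/4}+C/\log r$.
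\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Proposition \ref{PP}]
By \eqref{A3} and the bound $u\le\frac12\mu c$, the solution of \eqref{I2}, \eqref{I11} stays in a fixed compact subset of $\mathcal S$. Its time derivatives are bounded by \eqref{I12} and \eqref{G1}. The same holds for
\begin{equation}\label{L1}
w_r=\frac1{\lambda_+}\Big(P-\frac{ncu}r\Big),\qquad z_r=\frac1{\lambda_-}\Big(\frac{ncu}r-Q\Big).
\end{equation}
Hence $r_*=\infty$ by Theorem \ref{TA}(b).

A point with $\xi=L(t)+r>3\ep$ has label $\ell>\ep$, by \eqref{I12}. We claim that
\begin{equation}\label{L2}
\xi/4\le\ell\le4\xi .
\end{equation}
The first inequality follows from $L(t)\le\ell$ and $r\le3\ell$. As for the second, if $t\ge v/2$ then $L(t)\ge\ell/2$, while if $t\le v/2$ then $r\ge\ell/4$ by \eqref{A4}.

By \eqref{A1}, we have $|c-1-\ell^{-\beta}|\le2K\beta\ell^{-\beta}$ and $u\le Cr\ell^{-1-\beta}$. With \eqref{L2}, this gives \eqref{I8} for small $\beta$, which we now fix. Lemma \ref{LG}, \eqref{L1} and \eqref{L2} give \eqref{I9}, as well as Lipschitz bounds independent of $\ep$ on compact sets where $\xi>3\ep$.

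Extend the solution to $r<r_0$ as a function constant in $r$, and let $\ep\to0$. A subsequence converges locally uniformly in $[0,\infty)^2\setminus\{(0,0)\}$, and its first derivatives converge weakly-$*$. The limit satisfies \eqref{I1} almost everywhere, together with \eqref{I8} and \eqref{I9}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $[\sigma,u]$ be given by Proposition \ref{PP}. Since $u/r$ is locally bounded, the corresponding fields $[\vr,\vu]$ are locally Lipschitz in $(0,\infty)\times\R^N$, including at $x=0$, and solve \eqref{E1}.

The density is a constant multiple of $c^{1/\theta}$. By \eqref{I8}, it is bounded below by a positive multiple of $L(t)^{-\beta/\theta}$ on the ball $|x|\le L(t)$. Put
\[
q=\frac{\theta(N+2)}\beta .
\]
The integral of $\vr^q$ over this ball is then at least a positive multiple of $L(t)^{-2}$. For $t\le\frac12$ we have $L(t)\le(2t)^{1/(1+\beta)}$, so $L^{-2}$ is not integrable at $t=0$.

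For a large integer $j$, consider the reversed and rescaled solution
\[
V_j(t,r)=[\sigma,-u]\big(j(1-t),jr\big),\qquad0\le t<1,
\]
and put $\Ov V=[1/\theta,0]$. It has the required singularity at $t=1$, $r=0$. For $t=0$ we have $\xi\ge j$. Thus \eqref{I8} and \eqref{I9} show that the initial data, as functions on $\R^N$, differ from the constant state by at most $Cj^{-\beta}$. Their gradients are bounded by $C$, and by $C/\log j$ if $N\ge3$.

It remains to cut off at large radii. For $r\ge1$ and $0\leq t\leq1$ we have $|V_j-\Ov V|\le Cj^{-\beta}$ and $|\partial_rV_j|\le C/r$. Take a smooth function $\chi$ with $0\le\chi\le1$, equal to $1$ on $[0,3]$ and to $0$ on $[4,\infty)$. For $R_1\ge4$, consider the data
\[
\Ov V+\chi(r/R_1)\big(V_j(0,r)-\Ov V\big),\qquad r\ge R_1 .
\]
In the variables $(t/R_1,r/R_1)$, their Lipschitz constant is bounded independently of $j$ and $R_1$. We apply Theorem \ref{TA}(a) to \eqref{I1}, in a neighbourhood of $\Ov V$ where $c+|u|\le2$. If $R_1$ is a large constant and $j$ is large, we obtain a Lipschitz solution $W_j$ for $0\le t\le1$, $r\ge R_1+2t$. By local uniqueness, $W_j=V_j$ near $r=2R_1$, and $W_j=\Ov V$ for $r\ge5R_1$.

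Use $V_j$ for $r\le2R_1$ and $W_j$ for $r\ge2R_1$. The cut-off changes the gradient of the data by at most $Cj^{-\beta}$ beyond the bounds above. Hence all assertions hold with $R=5R_1$.
\end{proof}

\section{Tame data}\label{F}

We now prove Theorem \ref{T1}, with the exponent $q$ from Theorem \ref{T2}.

\begin{lemma}\label{LI}
Let $[\vr,\vu]$ be a classical solution on $[0,\tau]\times\Omega$ that equals a constant $[\Ov\vr,\Ov\vu]$ in $[0,\tau]\times B_0$, where $B_0$ is a small ball. Let $k\geq1$. Then there are $0<h\le\min\{\tau,1/k\}$ and classical solutions $[\tr_j,\tu_j]$ on $[0,h)$, equal to $[\vr,\vu]$ outside $B_0$, such that
\[
\int_0^h\int_{B_0}\tr_j^q\dd x\dd t=\infty .
\]
Their initial data converge to $[\vr,\vu](0,\cdot)$ in $C^{0,\alpha}$ for every $\alpha<1$, and in $W^{1,\infty}$ if $N\ge3$.
\end{lemma}

\begin{proof}
Let $x_0$ be the centre of $B_0$, and let $R$ and $[\vr_j,\vu_j]$ be given by Theorem \ref{T2}. Fix $h\le\min\{\tau,1/k\}$ so that $h(R+|\Ov\vu|)$ is less than the radius of $B_0$. Inside $B_0$, replace $[\vr,\vu]$ by
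\[
[\vr_j,\Ov\vu+\vu_j]\Big(\frac th,\frac{x-x_0-t\Ov\vu}h\Big).
\]
This is a solution by Galilean and scaling invariance, and it equals $[\Ov\vr,\Ov\vu]$ near $\partial B_0$. As $h$ does not depend on $j$, the data are bounded in $W^{1,\infty}$ and converge uniformly. By interpolation they converge in $C^{0,\alpha}$. The remaining assertions are immediate from Theorem \ref{T2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
(i) It suffices to show that $\mathcal F(B,k)\cap X^\alpha$ is nowhere dense in $X^\alpha$ for any ball $B$ and any $k$. Fix $x_0\in B$.

Smooth data that are constant near $x_0$ are dense in $X^\alpha$. Indeed, let $f$ be smooth, and let $\chi$ be a smooth cut-off function equal to $1$ near the origin. As $\eta\to0$, the functions
\[
f+\chi\Big(\frac{x-x_0}\eta\Big)\big(f(x_0)-f\big)
\]
converge to $f$ uniformly with bounded gradients, hence in $C^{0,\alpha}$.

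Such data have a smooth solution for a short time. By finite speed of propagation, it is constant in $[0,\tau]\times B_0$ for some $\tau>0$ and some ball $B_0\subset B$. Lemma \ref{LI} provides Lipschitz data converging to the given ones in $X^\alpha$. By Lemma \ref{LW}, none of them lies in the uniform closure of $\mathcal F(B,k)$. Thus the complement of the closure of $\mathcal F(B,k)\cap X^\alpha$ is open and dense in $X^\alpha$.

(ii) Let $Z$ be the set of initial data of classical solutions that, for a short time, equal $[\Ov\vr,\Ov\vu]$ in a neighbourhood of the point $0\in\Omega$. For $0<\delta<\Ov\vr$, let $Z_\delta$ be the intersection of the closure of $Z$ in $W^{1,\infty}$ with the open ball of radius $\delta$ centred at $[\Ov\vr,\Ov\vu]$. This is a non-empty Baire space, in which $Z\cap Z_\delta$ is dense.

Given an element of $Z\cap Z_\delta$, apply Lemma \ref{LI} with a ball $B_0$ that lies in the region where the solution is constant and has positive distance from $0$. The new data belong to $Z$ and converge to the given ones in $W^{1,\infty}$. By Lemma \ref{LW}, they lie outside the uniform closure of $\mathcal F(\Omega,k)$. So each $\mathcal F(\Omega,k)\cap Z_\delta$ is nowhere dense in $Z_\delta$, and these sets do not cover $Z_\delta$.
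\end{proof}

\begin{remark}
Smooth data are $q$-tame for every $q$, so the meagre set in Theorem \ref{T1} is dense. The exponent $q$ produced by our proof is very large, and we have not tried to optimize it. The hypothesis $N\ge2$ enters through the coupling terms in \eqref{I2}, which vanish for $n=0$.
\end{remark}

\section{Bounded data and the complete Euler system}\label{C}

Smooth functions are not dense in $L^\infty$, but the argument can be localized at a Lebesgue point if the entropy condition holds locally. We write
\begin{equation}\label{C2}
\partial_tU+\Div F(U)=0,\qquad U(0,\cdot)=U_0,
\end{equation}
for either of the following systems.
\begin{itemize}
\item The isentropic system \eqref{E1}. Here $U=[\vr,\vm]$, the state space is $\mathcal O=\{\vr>0\}$, and the entropy condition is \eqref{E3}.
\item The complete Euler system of an ideal gas, which expresses conservation of mass, momentum and total energy $e$. Here
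\[
U=[\vr,\vm,e],\qquad p=(\gamma-1)\Big(e-\frac{|\vm|^2}{2\vr}\Big),\qquad\mathcal O=\{\vr>0,\ p>0\},
\]
and the entropy condition is $\partial_t(\vr s)+\Div(s\vm)\ge0$, with $s=\log(p/\vr^\gamma)$.
\end{itemize}
In both cases $\mathcal O$ is open and convex, and the mathematical entropy ($E$ or $-\vr s$) has a positive definite Hessian. A \emph{bounded entropy solution} is a weak solution that takes values in a compact subset of $\mathcal O$ and satisfies the entropy condition in the weak sense, including the initial time. In contrast with Theorem \ref{T1}, vacuum is excluded here.

\begin{theorem}\label{T3}
Let $N\ge2$ and $\gamma>1$. For each of the two systems, the data admitting a bounded entropy solution on some time interval form a meagre subset of
\[
\big\{U_0\in L^\infty(\Omega)\ \big|\ \mbox{the essential range of }U_0\mbox{ lies in }\mathcal O\big\},
\]
endowed with the $L^\infty$ norm. The same is true in $\{U_0\in h^\alpha\ |\ U_0(\Omega)\subset\mathcal O\}$ for any $0\le\alpha<1$.
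\end{theorem}

\begin{proof}
Let $\mathcal K_k$ be compact convex subsets of $\mathcal O$ that increase and whose interiors exhaust $\mathcal O$. Let $\mathcal G_k$ be the set of data admitting an entropy solution on $[0,1/k]$ with values in $\mathcal K_k$. We show that each $\mathcal G_k$ is nowhere dense.

A classical solution of \eqref{E1} solves the complete system with constant entropy $s=\log a$. Therefore Theorem \ref{T2} and a Galilean transformation give the following in both cases. For any $\Ov U\in\mathcal O$ and $\delta>0$, there is a classical solution $V$ in $[0,1)\times\R^N$, with unbounded density, such that $V(0,\cdot)-\Ov U$ has compact support and is smaller than $\delta$ in $L^\infty$.

Let $U_0$ be a bounded datum, $x_0$ a Lebesgue point of $U_0$, and $\Ov U$ the Lebesgue value there. For small $\delta$ and $h$, define a datum on $\Omega$ by
\[
U_0^h(x)=U_0(x)+V\Big(0,\frac{x-x_0}h\Big)-\Ov U,\qquad\|U_0^h-U_0\|_{L^\infty}\le\delta .
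\]
We claim that $U_0^h$ lies outside the closure of $\mathcal G_k$ for small $h$.

Suppose not. Along a sequence $h\to0$, there are then entropy solutions $U^h$ on $[0,1/k]$, with values in $\mathcal K_k$, whose data are within distance $h$ of $U_0^h$ in $L^\infty$. Regard them as periodic solutions on $\R^N$. The rescaled solutions $U^h(ht,x_0+hx)$ are defined for $0\le t\le1$ when $h$ is small. Since $x_0$ is a Lebesgue point, their data converge to $V(0,\cdot)$ in $L^2_{\rm loc}$. By Theorem \ref{TB}, they converge to $V$ in $L^2_{\rm loc}([0,1)\times\R^N)$. Hence $V$ takes values in $\mathcal K_k$, contradicting the unboundedness of its density. As $\delta$ was arbitrary, $\mathcal G_k$ is nowhere dense in $L^\infty$.

For data in $h^\alpha$, Theorem \ref{TB} shows that a classical solution on $[0,h)$, $h\leq1/k$, whose data are a uniform limit of elements of $\mathcal G_k$, takes values in $\mathcal K_k$. The solutions constructed as in Lemma \ref{LI} leave $\mathcal K_k$ before time $h$. As in the proof of Theorem \ref{T1}(i), their data are dense. So $\mathcal G_k$ is nowhere dense in this topology too.
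\end{proof}

\appendix

\section{Classical solutions}

We record the standard results used above. The first concerns diagonal systems
\begin{equation}\label{AP}
\partial_sv_i+a_i(s,y,v)\,\partial_yv_i=f_i(s,y,v),\qquad i=1,2,
\end{equation}
with $a_1>a_2$. The coefficients are smooth for $v$ in an open set $\mathcal U$. They are bounded, with all their derivatives, when $s$ is bounded and $v$ lies in a compact subset of $\mathcal U$.

\begin{theorem}[see \cite{LY}]\label{TA}
{\rm (a)} Let Lipschitz data be given on an interval, with values in a compact subset of $\mathcal U$. Then \eqref{AP} has a Lipschitz solution with values in $\mathcal U$ in the domain of determinacy of this interval, for $0\le s\le s_0$. Here $s_0>0$ depends only on the coefficients, the compact set, and the Lipschitz constant of the data. Lipschitz solutions are unique in domains of determinacy.

{\rm (b)} Consider \eqref{AP} for $y\ge0$. Assume that $a_1$ and $-a_2$ are positive and bounded away from zero for $v$ in compact subsets of $\mathcal U$. Prescribe $v$ at $s=0$, with values in a compact subset of $\mathcal U$, and $v_1$ at $y=0$. Let these data be smooth, have bounded derivatives, and agree near the corner with a constant solution. Then there is a unique local smooth solution, and uniqueness holds in domains of determinacy. The solution can be continued as long as it stays in a compact subset of $\mathcal U$ and its first derivatives remain bounded.
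\end{theorem}

Part (a) is usually stated for $C^1$ data. Existence in the Lipschitz class follows by mollifying the data, because the life span and the estimates depend only on the $C^1$ norm. Uniqueness follows by integrating the difference of two solutions along characteristics.

The second result is the stability theorem of Dafermos and DiPerna.

\begin{theorem}[{\cite[Theorem 5.2.1]{Daf}}]\label{TB}
Let \eqref{C2} have an entropy with positive definite Hessian. Let $V$ be a Lipschitz solution and $U$ an entropy solution in $[0,T]\times\R^N$, both with values in a compact convex set $\mathcal K\subset\mathcal O$. Then, for every $R>0$ and a.a.\ $t\in(0,T)$,
\[
\int_{|x|<R}|U-V|^2(t,x)\dd x\le C_1e^{C_2t}\int_{|x|<R+C_1t}|U-V|^2(0,x)\dd x .
\]
The constant $C_1$ depends only on $\mathcal K$, while $C_2$ depends also on the Lipschitz constant of $V$.
\end{theorem}

\end{document}
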